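\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title[Minimal Ramsey graphs for cliques and cycles]{The order of the minimum degree of minimal Ramsey graphs for cliques and cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s_q(H_1,\ldots,H_q)$ be the smallest minimum degree of a minimal $q$-Ramsey graph for $(H_1,\ldots,H_q)$. Bishnoi, Boyadzhiyska, Clemens, Gupta, Lesgourgues, and Liebenau considered tuples of $q_1$ cycles $C_\ell$ and $q_2$ cliques $K_t$, and estimated this parameter up to logarithmic factors when two of $q_1,q_2,t$ are fixed. We show that it equals $q_1+\Theta(q_2\sqrt{q_1\log q}+q_2^2\log q)$ for fixed $t$, and that it is $\Theta(t^2)$ for fixed $q_1$ and fixed $q_2\geq 2$. For $q_2\geq2$ we also determine it up to logarithmic factors with no parameter fixed. In particular, $s_q(K_t)$ has order $q^2\log q$ for fixed $t$ and order $t^2$ for fixed $q$, and it always lies between $cq^2t^2/\log^2t$ and $Cq^2t^2\log^4q$. The last upper bound proves a conjecture of Bamberg, Bishnoi, and Lesgourgues.
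\end{abstract}

\maketitle

\section{Introduction}

Call a graph $G$ \emph{$q$-Ramsey} for $(H_1,\ldots,H_q)$ if, however its edges are colored with $1,\ldots,q$, some color $i$ contains a copy of $H_i$. Call it \emph{minimal} if none of its proper subgraphs has this property. We write $s_q(H_1,\ldots,H_q)$ for the least minimum degree of such a minimal graph, and $s_q(H)$ when every $H_i$ equals $H$. The parameter goes back to Burr, Erd\H{o}s, and Lov\'asz~\cite{BEL}, who proved that $s_2(K_t)=(t-1)^2$.

For more colors, much less is known. Fox, Grinshpun, Liebenau, Person, and Szab\'o~\cite{FGLPS} showed that, for fixed $t$, the value of $s_q(K_t)$ is $\Omega(q^2\log q/\log\log q)$ and at most $q^2$ times a power of $\log q$. Guo and Warnke~\cite{GW} found the order $q^2\log q$ for $t=3$. For larger fixed $t$, the best upper bound is $O(q^2\log^2q)$, due to Attwa, Mattheus, Szab\'o, and Verstra\"ete~\cite{AMSV}. For fixed $q\geq3$, H\`an, R\"odl, and Szab\'o~\cite{HRS} proved the bound $O(t^2\log^2t)$, while the lower bound has order $t^2$.

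Bamberg, Bishnoi, and Lesgourgues~\cite{BBL} conjectured that $s_q(K_t)$ is at most $q^2t^2$ up to logarithmic factors in all ranges. The closest result is
\[
s_q(K_t)=O\big(t^2q^{2+30/t}\log^{20}q\log^{20}t\big)\qquad\text{for large $t\leq q\log^2q$},
\]
also from~\cite{AMSV}. The known lower bounds in both variables are $\Omega(qt^2)$, from~\cite{DKM}, and $\Omega(q^2t)$, from~\cite{AMSV}.

The asymmetric multicolor problem was taken up by Bishnoi, Boyadzhiyska, Clemens, Gupta, Lesgourgues, and Liebenau~\cite{BBCGLL}. Let $\cT=\cT(q_1,q_2,\ell,t)$ be the tuple made of $q_1$ copies of $C_\ell$ and $q_2$ copies of $K_t$, and let $q=q_1+q_2$. Their main theorem states that
\begin{equation}\label{eq:old}
s_{q_2}(K_t)+q_1\leq s_q(\cT)\leq s_q(K_t).
\end{equation}
They also showed that $s_q(\cT)=(1+o(1))q_1$ when $q_2$ and $t$ are fixed.

We replace both sides of~\eqref{eq:old} by explicit bounds that match in several regimes. Throughout, $\ell\geq4$, $t\geq3$, $q_1\geq0$, $q_2\geq1$, and $q\geq2$. The case $q_1=0$ is allowed, so our results cover $s_q(K_t)$.

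\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that
\begin{enumerate}[label=(\roman*)]
\item $s_q(\cT)\leq\big(\sqrt{q_1}+Cq_2\sqrt{t^3\log t\log q}\,\big)^2$;
\item $s_q(\cT)\leq\big(\sqrt{q_1}+Cq_2t\big)^2$ whenever $t\geq(\log q)^{5/2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that
\begin{enumerate}[label=(\roman*)]
\item $s_q(\cT)\geq\big(\sqrt{q_1}+cq_2\sqrt{\log q}\,\big)^2$;
\item $s_q(\cT)\geq q_1+cq_2^2t^2/\log^2t$ whenever $q_2\geq2$.
\end{enumerate}
\end{theorem}

Together with the bound $s_{q_2}(K_t)\geq(t-1)^2$ for $q_2\geq 2$, these theorems give the following.

\begin{cor}\label{cor:main}\hfill
\begin{enumerate}[label=(\roman*)]
\item For fixed $t$, uniformly in $q_1$, $q_2$, and $\ell$,
\[s_q(\cT)=q_1+\Theta\big(q_2\sqrt{q_1\log q}+q_2^2\log q\big).\]
In particular, $s_q(K_t)=\Theta(q^2\log q)$.
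\item For fixed $q_1\geq0$ and $q_2\geq2$, we have $s_q(\cT)=\Theta(t^2)$. In particular, $s_q(K_t)=\Theta(t^2)$.
\item There are absolute constants $c,C>0$ such that, whenever $q_2\geq2$,
\[q_1+c\,\frac{q_2^2t^2}{\log^2t}\leq s_q(\cT)\leq 2q_1+Cq_2^2t^2\log^4q.\]
\end{enumerate}
\end{cor}

Parts (i) and (ii) close the logarithmic gaps in~\cite[Corollary~1.4]{BBCGLL}, and part (i) also gives the second-order term when $q_1$ is large. Part (iii) proves the conjecture from~\cite{BBL} and shows that it is sharp up to logarithms. The condition $q_2\geq2$ cannot be dropped, as $s_2(C_\ell,K_t)=2(t-1)$ by~\cite[Theorem~1.2]{BBCGLL}. When $q$ and $t$ both grow, a logarithmic gap remains.

The problem is closely tied to the Erd\H{o}s--Rogers function $f_{k,k+1}(n)$, the largest size of a $K_k$-free vertex set guaranteed in every $K_{k+1}$-free graph on $n$ vertices. Morris, Sahasrabudhe, and Verstra\"ete~\cite{MSV} recently proved that $f_{k,k+1}(n)=\Theta(\sqrt{n\log n})$ for fixed $k$. Given their theorem, Corollary~\ref{cor:main}(i) confirms the prediction $s_q(K_{k+1})=\Theta(qf_{k,k+1}(q)^2)$ of~\cite[Conjecture~5.2]{FGLPS}. We prove Theorem~\ref{thm:upper}(i) by extending their construction from one graph to many edge-disjoint graphs. Theorem~\ref{thm:upper}(ii) needs a different idea. Earlier constructions place complete multipartite graphs on the lines of a finite geometry, and they lose logarithms because a random set must meet every part. We use instead graphs in which a missing part can be repaired.

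\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} recalls the reduction to a packing problem and states our two constructions, Propositions~\ref{prop:large} and~\ref{prop:small}. Taking these for granted, we prove the results above in Section~\ref{sec:main}. The constructions occupy Sections~\ref{sec:large} and~\ref{sec:small}, and Section~\ref{sec:remarks} lists further consequences and open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural unless a base is shown, and $k=t-1$. A vertex set is \emph{$K_k$-free in $G$} if it induces no copy of $K_k$. We write $x_+=\max\{x,0\}$.

\subsection{The packing parameter}
A \emph{color pattern} is a sequence $G_1,\ldots,G_r$ of edge-disjoint graphs on a common vertex set $V$. It is \emph{$K_{k+1}$-free} if every $G_i$ is. It \emph{splits} if $V$ has a partition into possibly empty sets $V_1,\ldots,V_r$ with each $V_i$ being $K_k$-free in $G_i$.

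\begin{definition}
Let $P_{q_1,q_2}(k)$ be the least $n$ for which some $K_{k+1}$-free color pattern of $q_2$ graphs on $n$ vertices cannot be made to split by deleting at most $q_1$ vertices.
\end{definition}

This restates~\cite[Definition~4.1]{BBCGLL}, with the deleted vertices being those that receive a cycle-color. The next lemma is our only link to Ramsey graphs. The case $q_1=0$ is~\cite[Theorem~1.5]{FGLPS}.

\begin{lemma}[{\cite[Lemma~4.2]{BBCGLL}}]\label{lem:packing}
We have $s_q(\cT(q_1,q_2,\ell,t))=P_{q_1,q_2}(t-1)$.
\end{lemma}

\subsection{Known results}
Joret, Micek, Reed, and Smid~\cite[Corollary~2]{JMRS} proved that the vertices of any graph of order $y\geq2$ can be colored with $O(\sqrt{y/\log y})$ colors so that no maximal clique with at least two vertices is monochromatic. As noted in~\cite{MSV}, taking the largest color class gives the following.

\begin{lemma}\label{lem:JMRS}
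There is an absolute constant $c_0>0$ such that, for $k\geq2$, every $K_{k+1}$-free graph on $y\geq1$ vertices has a $K_k$-free set of size at least $c_0\sqrt{y\log(y+1)}$.
\end{lemma}

We also use the method of Kleitman and Winston~\cite{KW}, in the form of~\cite[Lemma~1]{Sam} applied to the complement.

\begin{lemma}\label{lem:KW}
Let $G$ be a graph on $y$ vertices, let $\beta\in[0,1]$, and let $a,h$ be positive integers with $y\leq e^{\beta h}a$. If every set $U$ of at least $a$ vertices spans at least $\beta\binom{|U|}2$ non-edges, then for every $s\geq h$ the graph $G$ has at most $\binom yh\binom a{s-h}$ copies of $K_s$.
\end{lemma}

The last tool is Sz\H{o}nyi's extension of the R\'edei--Megyesi theorem.

\begin{lemma}[{\cite[Theorem~5.2]{Sz}}]\label{lem:directions}
Let $p$ be prime and let $U\subseteq\mathbb F_p^2$ be a non-collinear set with $|U|\leq p$. Then the lines joining pairs of points of $U$ have at least $(|U|+3)/2$ distinct directions.
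\end{lemma}

\subsection{Good patterns}
Call a color pattern \emph{$(k,x)$-good} if it is $K_{k+1}$-free and every set of at least $x$ vertices contains a copy of $K_k$ in each of its graphs. Our main technical results are the following.

\begin{prop}\label{prop:large}
There are constants $k_0$ and $C_1\geq1$ such that, if $k\geq k_0$, $\log n\leq10k^{2/5}$, and $1\leq r\leq\sqrt n/k$, then there is a $(k,C_1k\sqrt n)$-good pattern of $r$ graphs on $n$ vertices.
\end{prop}

\begin{prop}\label{prop:small}
There are constants $n_0$ and $C_2$ such that the following holds. Let $n\geq n_0$, $2\leq k\leq\log^3n$, and $\xi=C_2\sqrt{k^3\log(2k)\log n}$. If $1\leq r\leq\sqrt n/\xi$, then there is a $(k,\xi\sqrt n)$-good pattern of $r$ graphs on $n$ vertices.
\end{prop}

\section{Proof of Theorems~\ref{thm:upper} and~\ref{thm:lower}}\label{sec:main}

By Lemma~\ref{lem:packing}, it suffices to bound $P_{q_1,q_2}(k)$.

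\subsection{Upper bounds}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $\xi\geq1$, put $n=\lceil(\sqrt{q_1}+q_2\xi)^2\rceil$. Then $n-q_1\geq q_2\xi\sqrt n$. So after deleting at most $q_1$ vertices, any partition into $q_2$ parts has a part of size at least $\xi\sqrt n$. A $(k,\xi\sqrt n)$-good pattern of $q_2$ graphs on $n$ vertices therefore gives
\[P_{q_1,q_2}(k)\leq n\leq(\sqrt{q_1}+2q_2\xi)^2.\]
Note also that $q_2\leq\sqrt n/\xi$ and $\log n\leq2\log(q\xi)+1$.

Let $k_1\geq k_0$ be a large absolute constant. Suppose first that $k\geq k_1$ and $t\geq(\log q)^{5/2}$. For $\xi=C_1k$ we have $\log n\leq10k^{2/5}$, so Proposition~\ref{prop:large} applies. This proves (ii), and hence (i), in this case.

Otherwise $k\leq\max\{k_1,(\log q)^{5/2}\}$. Take $\xi=C_3\sqrt{k^3\log(2k)\log q}$, where $C_3$ is a sufficiently large constant. Since $n\geq\max\{q,C_3^2\}$, we have $n\geq n_0$ and $k\leq\log^3n$. Moreover $\log n=O(\log q+\log C_3)$, so $C_2^2\log n\leq C_3^2\log q$. Proposition~\ref{prop:small} now supplies the required pattern, which proves (i). If the hypothesis of (ii) holds in this case, then $t$ and $q$ are bounded by absolute constants, and (ii) follows from (i).
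\end{proof}

\subsection{Lower bounds}
As in~\cite{FGLPS}, we split a pattern by removing large $K_k$-free sets, one color at a time.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Take a pattern on $y_0=P_{q_1,q_2}(k)$ vertices as in the definition. For $i=1,\ldots,q_2$, remove from the remaining vertices a largest set that is $K_k$-free in $G_i$, and let $y_i$ be the number of vertices left. Then $y_{q_2}>q_1$, and Lemma~\ref{lem:JMRS} gives
\[\sqrt{y_{i-1}}-\sqrt{y_i}\geq\frac{y_{i-1}-y_i}{2\sqrt{y_{i-1}}}\geq\frac{c_0}2\sqrt{\log(y_{i-1}+1)}.\]
Each step removes a vertex, so $y_{i-1}+1\geq q/2+1\geq\sqrt q$ for $i\leq\lceil q_2/2\rceil$. Summing over $i$ yields $\sqrt{y_0}\geq\sqrt{q_1}+c_0q_2\sqrt{\log q}/6$.
\end{proof}

For part (ii), we use the fact that the colors compete for edges. A set that is nearly complete in one color is nearly independent in most others. If a color has few such sets, then a random set contains few of its cliques.

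\begin{lemma}\label{lem:freeset}
There is an absolute constant $\eps>0$ such that the following holds for $r\geq36$ and $k\geq2$. In every color pattern of $r$ graphs on $n\leq\eps r^2k^2/\log^2k$ vertices, some graph has a $K_k$-free set of size at least $3n/r$.
\end{lemma}

\begin{proof}
We may assume that $3n/r>k-1$, since smaller sets are trivially $K_k$-free. Let $G$ be a graph of the pattern with the fewest edges, so that its average degree is at most $n/r$. Put $a=\lceil 6n/(r(k-1))\rceil$. Then
\begin{equation}\label{eq:a}
a\leq\frac{9n}{r(k-1)}\leq\frac{18\eps rk}{\log^2k}.
\end{equation}
Call an $a$-set \emph{dense} if it spans at most $a(r-1)/2$ non-edges of $G$.

\emph{Case 1: there are $k-1$ disjoint dense sets.} One of the other $r-1$ graphs has at most $(k-1)a/2$ edges inside these sets. Deleting an endpoint of each such edge leaves at least $(k-1)a/2\geq3n/r$ vertices. They form a union of $k-1$ independent sets of that graph, and hence a $K_k$-free set.

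\emph{Case 2: there are no $k-1$ disjoint dense sets.} Remove the sets of a maximal family of disjoint dense sets, which cover at most $9n/r\leq n/4$ vertices. Remove also the at most $n/2$ vertices of degree more than $2n/r$ in $G$. The remaining set $W$ has $|W|\geq n/4\geq a$ and contains no dense set. In particular $\binom a2>a(r-1)/2$, so $a>r$. By~\eqref{eq:a}, we may therefore assume that $k$ is large, by taking $\eps$ small.

Let $\beta=r/(2a)$. By averaging over $a$-subsets, every $U\subseteq W$ with $|U|\geq a$ spans at least $\beta\binom{|U|}2$ non-edges. Put $h=\lceil\beta^{-1}\log k\rceil$. Then $h\leq72\eps k/\log k$ by~\eqref{eq:a}, and so $s:=k-1-h\geq k/2$. Each $v\in W$ has at most $2n/r\leq ka\leq e^{\beta h}a$ neighbors in $W$. By Lemma~\ref{lem:KW}, they span at most $(2n/r)^h\binom as$ copies of $K_{k-1}$.

Let $S$ contain each vertex of $W$ independently with probability $p=24/r$. Given $v\in S$, the expected number of copies of $K_k$ in $G[S]$ through $v$ is at most
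\[
\Big(\frac{2np}{r}\Big)^h\Big(\frac{eap}{s}\Big)^s\leq k^{2h}\Big(\frac{864e\eps}{\log^2k}\Big)^{s}\leq e^{144\eps k-k/2}\leq\frac12 .
\]
The vertices of $S$ lying in no copy of $K_k$ in $G[S]$ thus form a $K_k$-free set of expected size at least $p|W|/2\geq3n/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Every pattern with at least two graphs and fewer than $k^2$ vertices splits. Indeed, let $V_2$ be the union of a maximal family of disjoint copies of $K_k$ in $G_1$, and let $V_1$ be the rest. Then $V_1$ is $K_k$-free in $G_1$, and $V_2$ is a union of fewer than $k$ independent sets of $G_2$.

Let $c'=\min\{\eps,10^{-4}\}$. We show by induction on $r\geq2$ that every pattern of $r$ graphs on $n\leq c'r^2k^2/\log^2k$ vertices splits. For $r\leq35$ we have $n<k^2$. For $r\geq36$, remove the set given by Lemma~\ref{lem:freeset}, together with its color. As $(1-3/r)r^2\leq(r-1)^2$, the induction hypothesis applies to what remains. Hence $P_{q_1,q_2}(k)>q_1+c'q_2^2k^2/\log^2k$.
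\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), expand the squares in the first parts of the two theorems. For (ii), combine Theorem~\ref{thm:upper}(ii) with the bound $P_{q_1,q_2}(k)\geq k^2$ just proved. For the upper bound in (iii), use $(x+y)^2\leq2x^2+2y^2$ and Theorem~\ref{thm:upper}, noting that $t\log t\log q=O(\log^4q)$ when $t<(\log q)^{5/2}$.
\end{proof}

\section{Existence of good patterns for large cliques}\label{sec:large}

In this section we prove Proposition~\ref{prop:large}. Following the approach of~\cite{DR,FGLPS,HRS}, we place a random blow-up of a fixed $K_{k+1}$-free graph on each line of a geometry. The new ingredient is the choice of this graph.

\subsection{Gadgets}
Given a graph $F$ with weights $w\colon V(F)\to(0,\infty)$, let $F_w$ be the random induced subgraph that keeps each vertex $v$ independently with probability $1-e^{-w(v)}$.

\begin{definition}
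The pair $(F,w)$ is a \emph{$(k,W,\delta)$-gadget} if $F$ is $K_{k+1}$-free, the total weight is at most $W$, and $F_w$ is $K_k$-free with probability at most $\delta$.
\end{definition}

The clique $K_k$ needs total weight about $k\log k$ to reach $\delta=1/2$. We will achieve a far smaller $\delta$ with weight $O(k)$. We start from a set system in the spirit of Behrend~\cite{Beh} and of Ruzsa and Szemer\'edi~\cite{RS}. Call the members of a set system \emph{lines}, and call two points \emph{collinear} if they share a line.

\begin{lemma}\label{lem:design}
For every integer $u\geq2$ there is a system $\cB$ of $u^{10}$ lines of size $u$, on a set $Z$ of at most $4u^9$ points, such that two lines share at most one point and every set of pairwise collinear points lies in a line.
\end{lemma}

\begin{proof}
For $x\in[u^3]\times[u^5]$ and $y\in[u^2]$, take the line $\{(a,x+a(y,y^2)):0\leq a<u\}$, and call $(y,y^2)$ its direction. The union $Z$ of these lines lies in $\{0,\ldots,u-1\}\times[2u^3]\times[2u^5]$. Two points of a line determine $x$ and $y$.

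Three pairwise collinear points have distinct first coordinates $a<b<c$. The directions of the lines joining them satisfy $(c-a)\delta_{ac}=(b-a)\delta_{ab}+(c-b)\delta_{bc}$. By strict convexity of the parabola, the three directions agree, so the three lines coincide. Hence the line through two points of a pairwise collinear set contains all the others.
\end{proof}

The next lemma joins many gadgets and adds a light structure that can replace any one of them.

\begin{lemma}\label{lem:repair}
If a $(k,W,\delta)$-gadget exists, then for every integer $u\geq2$ so does a $(k',W',\delta')$-gadget with
\[k'=(u^{10}+u-1)k,\qquad W'=(1+10/u)u^{10}W,\qquad\delta'=u^{22}\delta^2.\]
\end{lemma}

\begin{proof}
Let $(F,w)$ be the given gadget, and take $Z$ and $\cB$ from Lemma~\ref{lem:design}. The new graph has a part for each line and each point. For $B\in\cB$, the part $F_B$ has vertices $(v,B,z)$ with $v\in V(F)$ and $z\in B$, each of weight $w(v)/(u-1)$. We call $z$ the \emph{label} of such a vertex. For $z\in Z$, the part $F_z$ has vertices $(v,z)$ with $v\in V(F)$, each of weight $2w(v)$. Two vertices of the same part are adjacent when their first coordinates are adjacent in $F$. Between parts, we join
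\begin{itemize}
\item all of $F_B$ to all of $F_{B'}$, for distinct lines $B,B'$;
\item all of $F_z$ to all of $F_{z'}$, for distinct collinear points $z,z'$;
\item all of $F_z$ to every vertex $(v,B,z')$ with $z'\neq z$.
\end{itemize}
The total weight is at most $\big(\frac u{u-1}u^{10}+8u^9\big)W\leq W'$.

A clique has at most $k$ vertices in each part. The points $z$ for which it meets $F_z$ are pairwise collinear, so they lie in a line $B$. Either there are fewer than $u$ of them, or they make up all of $B$, in which case the clique misses $F_B$. In both cases it meets at most $u^{10}+u-1$ parts. So the new graph is $K_{k'+1}$-free.

Now pass to the random induced subgraph. Say that $F_z$ \emph{fails} if its surviving vertices span no $K_k$. This has probability at most $\delta^2$, because doubling the weights amounts to taking the union of two independent samples. Say that $F_B$ \emph{fails} if, for some $z\in B$, its surviving vertices with label other than $z$ span no $K_k$. For fixed $z$, the first coordinates of these vertices are distributed as $V(F_w)$. So $F_B$ fails with probability at most $u\delta$, independently for different lines. Consequently, with probability at least
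\[1-4u^9\delta^2-\tbinom{u^{10}}2(u\delta)^2\geq1-\delta',\]
no $F_z$ fails and there is a line $B$ such that no $F_{B'}$ with $B'\neq B$ fails. In that event, choose a surviving $K_k$ in $F_z$ for each $z\in B$. For each $B'\neq B$, choose a surviving $K_k$ in $F_{B'}$ with no label in $B$, which is possible as $|B\cap B'|\leq1$. Together these form a copy of $K_{k'}$.
\end{proof}

We iterate this lemma and then substitute the result into the complement of a shift graph. The relevant property of shift graphs is due to Alon~\cite[Theorem~1.3]{Alon}, and we include its short proof.

\begin{lemma}\label{lem:gadget}
There is an integer $C_0$ such that a $(k,C_0k,\exp(-k^{4/9}))$-gadget exists for every sufficiently large $k$.
\end{lemma}

\begin{proof}
A single vertex of weight $33$ is a $(1,33,e^{-33})$-gadget. Apply Lemma~\ref{lem:repair} with $u=2,4,\ldots,2^i$ in turn. The result is a $(\kappa_i,W_i,\delta_i)$-gadget with
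\[\kappa_i\leq2^{11i^2},\qquad W_i\leq33e^{10}\kappa_i,\qquad\delta_i\leq\exp\big(-2^i-16(i+2)\big),\]
where the last bound follows by induction from $2^{22}\leq e^{16}$. Take $i=\lceil\log_2(2\log k)\rceil$, so that $\delta_i\leq k^{-2}$ and $\kappa_i=k^{o(1)}$. Let $m=\lfloor\sqrt{k/\kappa_i}\rfloor=k^{1/2-o(1)}$.

Take a copy of this gadget for each ordered pair $(a,b)$ of distinct elements of $[2m]$. Join the copies $(a,b)$ and $(a',b')$ completely if $a\neq b'$ and $a'\neq b$. Among the copies met by a clique, no first coordinate is also a second coordinate. So a clique meets at most $m^2$ copies and has at most $m^2\kappa_i$ vertices.

Say that a copy fails if its surviving vertices span no $K_{\kappa_i}$. If at most $m$ copies fail, choose an $m$-set $X\subseteq[2m]$ avoiding their first coordinates. The copies indexed by $X\times([2m]\setminus X)$ then yield a surviving clique of order $m^2\kappa_i$. More than $m$ copies fail with probability at most $(4m^2k^{-2})^{m+1}\leq e^{-m}$.

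Finally, add $k-m^2\kappa_i\leq3m\kappa_i=k^{1/2+o(1)}$ vertices, each of weight $2k^{4/9}$ and adjacent to all other vertices. The resulting graph is $K_{k+1}$-free and has total weight at most $4m^2W_i+k\leq(132e^{10}+1)k$. It has no surviving $K_k$ with probability at most $e^{-m}+k\exp(-2k^{4/9})\leq\exp(-k^{4/9})$.
\end{proof}

\subsection{Construction of the pattern}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Let $(F,w)$ be given by Lemma~\ref{lem:gadget}, let $\mu$ be the probability distribution proportional to $w$, and put $x=2C_0k$. Take a Poisson number of independent samples from $\mu$, with mean equal to the total weight. The set obtained is distributed as $V(F_w)$, and by Markov's inequality there are at most $x$ samples with probability at least $1/2$. By monotonicity,
\begin{equation}\label{eq:sample}
\mathbb P(\text{$x$ independent samples from $\mu$ span no $K_k$})\leq2\exp(-k^{4/9}).
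\end{equation}

Choose a prime $p$ with $\sqrt n<p\leq2\sqrt n$, so that $p>rk$. Assign to each of the $r$ colors its own set of $d=\lfloor k/2\rfloor$ directions in $\mathbb F_p^2$. For every line $L$ whose direction has a color $i$, choose $f_L\colon L\to V(F)$, with all values independent and distributed as $\mu$. Join $u,v\in L$ in $G_i$ if $f_L(u)f_L(v)\in E(F)$. The graphs $G_i$ are edge-disjoint. A copy of $K_{k+1}$ in $G_i$ cannot be collinear, because $F$ is $K_{k+1}$-free. It cannot be non-collinear either, since by Lemma~\ref{lem:directions} it would use more than $d$ directions.

Fix $i$ and a set $S$ of $2xp$ points. In each direction of color $i$, the $p$ parallel lines contain at least $|S|/x-p=p$ disjoint $x$-subsets of $S$, each lying in one line. The maps on these $dp$ sets are independent. By~\eqref{eq:sample}, the set $S$ is $K_k$-free in $G_i$ with probability at most
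\[\big(2\exp(-k^{4/9})\big)^{dp}\leq\exp(-k^{13/9}p/4).\]
There are at most $p^{4xp+1}=\exp(O(k^{7/5}p))$ choices for $i$ and $S$. As $13/9>7/5$, some outcome is $(k,2xp)$-good when $k$ is large. Restricting it to any $n$ points proves the proposition with $C_1=8C_0$.
\end{proof}

\section{Existence of good patterns for small cliques}\label{sec:small}

We now prove Proposition~\ref{prop:small}. Each graph is made from two blow-ups of smaller random graphs, an idea of Hefty, Horn, King, and Pfender~\cite{HHKP}. The use of random complete multipartite graphs in this setting, the deletion of mixed triangles, and the analysis through closed pairs follow Morris, Sahasrabudhe, and Verstra\"ete~\cite{MSV}. They treat a single graph, and they remark that its dependence on $k$ can be brought down to the one we obtain. Our additions are the control of overlaps between colors and a short sampling argument for counting closed pairs.

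Throughout, $n$ is large and all asymptotics are uniform in $2\leq k\leq\log^3n$. Set
\begin{gather*}
N=\lceil n^{4/5}\rceil,\qquad m=\Big\lceil10^4\sqrt{k^3\log(2k)\,n\log n}\Big\rceil,\qquad M=\Big\lceil\frac{2m\log n}{\log(2k)}\Big\rceil,\\
\rho=\frac{4\log(2k)}m,\qquad\sigma=k\rho,\qquad d=\sigma M,\qquad\gamma=\frac1{10^4k}.
\end{gather*}
Then $m$, $M$, and $1/\sigma$ are all $n^{1/2+o(1)}$, and
\begin{equation}\label{eq:param}
8k\log n\leq d\leq9k\log n,\qquad 12d\sigma n/m\leq\gamma.
\end{equation}
We construct a $(k,20m)$-good pattern of $r$ graphs on $[n]$ for any $r\leq n/m$. This proves the proposition with $C_2=21\cdot10^4$.

\subsection{Construction of the pattern}
We refer to elements of $[n]$ as vertices and to elements of $[N]$ as points. Fix maps $\pi_1,\pi_2\colon[n]\to[N]$ with fibers of size at most $2n/N$, such that every set of $20m$ vertices has an $m$-subset on which $\pi_1$ or $\pi_2$ is injective. Two uniformly random maps work with high probability. Indeed, Chernoff's inequality bounds the fibers, and the probability that some $20m$ vertices have both images of size less than $m$ is at most
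\[N^{2m}\binom n{20m}\Big(\frac mN\Big)^{40m}\leq\Big(N^2\Big(\frac{nm}{N^2}\Big)^{20}\Big)^m=o(1).\]

For each $(g,i)\in[r]\times[2]$ we independently generate a \emph{layer}. It consists of sets $U_{j,a}\subseteq[N]$ for $j\in[M]$ and $a\in[k]$, each containing each point independently with probability $\rho$. Its \emph{blocks} are the sets $B_j=\bigcup_aU_{j,a}$, so a point lies in a given block with probability at most $\sigma$. Let $\Lambda^j_{g,i}$ be the graph on $[N]$ formed by cliques on $B_1,\ldots,B_j$, and let $\Lambda_{g,i}=\Lambda^M_{g,i}$.

Let $B_j'$ consist of the points that lie in exactly one of $U_{j,1},\ldots,U_{j,k}$ and have no $\Lambda^{j-1}_{g,i}$-neighbor in $B_j$. Let $E_j$ consist of the pairs in $B_j'$ that lie in different sets $U_{j,a}$ and have no common neighbor in $\Lambda^{j-1}_{g,i}$. Put $H_{g,i}=\bigcup_jE_j$. A pair $uv$ of vertices is an \emph{edge of type $i$} in $G_g$ if
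\begin{enumerate}[label=(E\arabic*)]
\item $\pi_i(u)\pi_i(v)$ is an edge of $H_{g,i}$;\label{E1}
\item $\pi_{3-i}(u)$ and $\pi_{3-i}(v)$ are at distance more than two in $\Lambda_{g,3-i}$;\label{E2}
\item $\pi_{i'}(u)\pi_{i'}(v)$ is not an edge of $\Lambda_{g',i'}$ for any $g'\neq g$ and $i'\in[2]$.\label{E3}
\end{enumerate}
The graph $G_g$ consists of its edges of both types.

\begin{lemma}\label{lem:free}
The graphs $G_1,\ldots,G_r$ form a $K_{k+1}$-free color pattern.
\end{lemma}

\begin{proof}
They are edge-disjoint by~\ref{E1} and~\ref{E3}. By~\ref{E2}, no edge has both types, and no triangle has two edges of one type and one of the other. So all edges of a clique in $G_g$ have the same type $i$, and $\pi_i$ maps it injectively to a clique $K$ of $H_{g,i}$.

Let $j$ be largest such that $E_j$ contains an edge $xy$ of $K$. Any other point of $K$ is joined to $x$ or $y$ in $E_j$, since $x$ and $y$ have no common neighbor in $\Lambda_{g,i}^{j-1}$. Hence $K\subseteq B_j'$. This set is independent in $\Lambda_{g,i}^{j-1}$, so all edges of $K$ lie in the $k$-partite graph $E_j$.
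\end{proof}

\subsection{Typical layers}
Let $z=\lceil\gamma^{-1}\log n\rceil$.

\begin{lemma}\label{lem:typical}
With high probability, the following hold.
\begin{enumerate}[label=(\alph*)]
\item In every layer, each block has at most $2\sigma N$ points and each point lies in at most $3d$ blocks.
\item In every layer, each set $X$ of at most $\gamma^{-2}$ points satisfies $\sum_j(|B_j\cap X|-1)_+\leq\frac95|X|+2$.
\item For each $i\in[2]$ and each set $X$ of at most $z$ points, at most $\gamma z^2$ blocks of the layers $(1,i),\ldots,(r,i)$ contain two or more points of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Chernoff's inequality, as $d\geq16\log n$ and $\sigma N=n^{3/10+o(1)}$.

For (b), let $\lambda=n^{0.49}$. Since $|X|=n^{o(1)}$,
\[\mathbb E\,\lambda^{(|B_j\cap X|-1)_+}\leq1+\sum_{h\geq2}(\sigma|X|)^h\lambda^{h-1}\leq1+2\lambda\sigma^2|X|^2\leq1+\frac1M.\]
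By independence and Markov's inequality, a given $X$ fails in a given layer with probability at most $e\lambda^{-9|X|/5-2}$. The total failure probability is at most $2er\lambda^{-2}\sum_{h\geq1}(N\lambda^{-9/5})^h=o(1)$.

For (c), we may assume that $|X|=z$. By~\eqref{eq:param} we have $rM\sigma^2\leq\gamma/12$, so the number of blocks in question is binomial with mean at most $\gamma z^2/24$. It exceeds $\gamma z^2$ with probability at most $(e/24)^{\gamma z^2}\leq n^{-z}$. A union bound over at most $2N^z$ choices completes the proof.
\end{proof}

\begin{lemma}\label{lem:closed}
Assume that (a)--(c) hold. Let $S$ be a set of $m$ vertices, let $i\in[2]$, and choose $u,v\in S$ uniformly and independently. Then
\begin{enumerate}[label=(\roman*)]
\item for each $g$, the points $\pi_i(u)$ and $\pi_i(v)$ are at distance at most two in $\Lambda_{g,i}$ with probability at most $300\gamma$;
\item these points are adjacent in $\bigcup_g\Lambda_{g,i}$ with probability at most $5\gamma$.
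\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be the distribution of $\pi_i(u)$, so that $\nu(X)\leq2n|X|/(Nm)$ for every $X\subseteq[N]$. By (a) and~\eqref{eq:param}, every block $B$ has $\nu(B)\leq\gamma/(3d)$. Likewise, every closed neighborhood $\Gamma(x)$ in $\Lambda_{g,i}$ has at most $6d\sigma N$ points, and so $\nu(\Gamma(x))\leq\gamma$.

(i) The distance is at most one with probability at most $\gamma$. Let $\theta$ be the probability that it is exactly two. For each pair of points at distance two, fix a common neighbor $w(x,y)$. Draw $s=\lfloor1/(6\gamma)\rfloor$ independent points $x_1,\ldots,x_s$ from $\nu$. Call $\{a,b\}\subseteq[s]$ \emph{isolated} if $x_a$ and $x_b$ are at distance two and
\[\Gamma(x_a)\cup\Gamma(x_b)\cup\Gamma(w(x_a,x_b))\]
contains no $x_{a'}$ with $a'\notin\{a,b\}$. This union has measure at most $3\gamma$, so the number $Y$ of isolated pairs satisfies $\mathbb EY\geq\frac12\binom s2\theta$.

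Let $X_1$ be the set of sampled points belonging to isolated pairs, and let $X_2$ be the set of the chosen common neighbors of these pairs. Then $X_1$ is independent in $\Lambda_{g,i}$, the two sets are disjoint, $|X_2|=Y$, and each point of $X_2$ has two neighbors in $X_1$. Thus no block of this layer contains two points of $X_1$, and each point of $X_2$ lies in at least two blocks meeting $X_1$. Apply (b) to $X=X_1\cup X_2$, which has at most $s^2$ points. A block $B$ meeting $X_1$ contributes $|B\cap X_2|$ to the sum, so
\[2Y\leq\tfrac95(s+Y)+2.\]
Hence $Y\leq10s$ always, and $\theta\leq40/(s-1)\leq280\gamma$.

(ii) Let $\theta'$ be the probability in question. For each edge of $\bigcup_g\Lambda_{g,i}$, fix a block containing it. Draw $z$ independent points from $\nu$, and count the pairs of samples that form an edge whose chosen block contains no other sample. Since $z\gamma/(3d)\leq1/2$, the expected count is at least $\frac12\binom z2\theta'$. Different counted pairs have different blocks, so by (c) the count is at most $\gamma z^2$. This gives $\theta'\leq5\gamma$.
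\end{proof}

\subsection{Finding the cliques}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Fix $(g,i)$ and a set $S$ of $m$ vertices on which $\pi_i$ is injective. Reveal all other layers first, and then the layer $(g,i)$ one block at a time. Call $(u,v)\in S\times S$ \emph{closed at step $j$} if it violates~\ref{E2} or~\ref{E3}, or if $\pi_i(u)$ and $\pi_i(v)$ are at distance at most two in $\Lambda^{j-1}_{g,i}$. In particular, every pair $(u,u)$ is closed.

Let $\cE_j$ be the event that at most $m^2/(16k)$ ordered pairs are closed at step $j$ and that $\Lambda_{g,i}^{j-1}$ has maximum degree at most $6d\sigma N$. This event is determined before the $j$th block is revealed. By Lemma~\ref{lem:closed}, properties (a)--(c) imply every $\cE_j$, because $(300+300+5+5)\gamma\leq1/(16k)$.

Condition on a history in which $\cE_j$ holds. Discard the vertices of $S$ that form a closed pair with more than $m/(4k)$ vertices; there are at most $m/4$ of them. Reveal $U_{j,1},\ldots,U_{j,k}$ in turn. At stage $a$, look for an undiscarded vertex $v_a$ that forms no closed pair with $v_1,\ldots,v_{a-1}$ and has $\pi_i(v_a)\in U_{j,a}$. Each stage has at least $m/2$ candidates, with distinct images under $\pi_i$. So the search fails with probability at most $ke^{-\rho m/2}=1/(4k)$.

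Furthermore, the probability that some point of $\pi_i(S)$ lies in $B_j\setminus B_j'$ is at most
\[m\sigma^2+m\cdot6d\sigma N\cdot\sigma^2=n^{-1/5+o(1)}\leq\frac1{4k}.\]
If neither of these events occurs, then every pair from $v_1,\ldots,v_k$ satisfies~\ref{E1}--\ref{E3}, and $G_g[S]$ contains $K_k$.

It follows that, with probability at most $(2k)^{-M}\leq n^{-2m}$, all the events $\cE_j$ hold and yet $S$ is $K_k$-free in $G_g$. There are at most $2rn^m$ choices of $(g,i,S)$. By Lemma~\ref{lem:typical}, with high probability every such $S$ contains a copy of $K_k$ in every $G_g$. The choice of $\pi_1,\pi_2$ and Lemma~\ref{lem:free} now show that the pattern is $(k,20m)$-good.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The gadgets of Section~\ref{sec:large} have two further consequences. First, for fixed $r$ and large $k$, Proposition~\ref{prop:large} gives a $K_{k+1}$-free graph on $O(k^2)$ vertices in which every $r$-coloring of the vertices has a monochromatic $K_k$. This removes the factor $\log^2k$ from the vertex Folkman bound of~\cite{HRS}.

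Second, Friedgut, Kalai, and Kindler conjectured the following (see~\cite[Conjecture~1.6]{Alon}). For each $\alpha\in(0,1/2)$ there is $\eps>0$ such that, in every $n$-vertex graph with independence number $\alpha n$, a uniformly random vertex subset has expected independence number at most $(\alpha-\eps)n$. To see that this fails, take $n=6C_0k$ independent samples from $\mu$ as vertices, and join two of them when they are adjacent in $F$. This graph is $K_{k+1}$-free. By~\eqref{eq:sample}, for some outcome a uniformly random vertex subset contains $K_k$ with probability $1-o(1)$. The complements of these graphs are counterexamples with $\alpha=1/(6C_0)$.

When $q$ and $t$ both grow, our bounds do not match up to a constant. For $t\geq(\log q)^{5/2}$, the only loss is the factor $\log^2t$ from Lemma~\ref{lem:freeset}. That lemma does not use $K_{k+1}$-freeness, which might help to remove it.

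\begin{problem}
Is $s_q(K_t)=\Omega(q^2t^2)$ for all $q\geq 2$ and $t\geq 3$? Is $s_q(K_t)=O(q^2t^2\log q)$ in the same range?
\end{problem}

Finally, Corollary~\ref{cor:main}(iii) leaves out the case of a single clique. Here $P_{q_1,1}(k)$ is the least order of a $K_{k+1}$-free graph whose copies of $K_k$ cannot all be met by $q_1$ vertices. Its behavior for large $k$ is connected to the conjecture of Bollob\'as, Erd\H{o}s, and Tuza on hitting all maximum independent sets (see~\cite{Alon}).

\begin{problem}
Determine $P_{q_1,1}(k)$ up to logarithmic factors when $q_1$ and $k$ both grow.
\end{problem}

\end{document}
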